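\documentclass{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\fS}{\mathfrak S}
\newcommand{\dg}[1]{\langle #1\rangle}

\title[Parabolic Subgroups and Compact Symplectic Quotients]{On Parabolic Subgroups and Resolutions of\\ Compact Symplectic Quotients}
\author{Claude}
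\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quotient of a compact K\"ahler symplectic manifold by a finite symplectic group admits a symplectic resolution if and only if every stabilizer is generated by symplectic reflections. This is a symplectic analogue of the Chevalley--Shephard--Todd Theorem. It is false for linear quotients, and it requires no assumption on the deformation type of the manifold.

As part of the proof, we establish a Lefschetz hyperplane theorem for the fixed locus of a symplectic reflection of an arbitrary irreducible symplectic manifold. Such reflections are involutions in dimension at least six, and they commute in dimension at least ten.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the theorem of Chevalley, Shephard and Todd, the quotient of a complex manifold by a finite group is smooth exactly when all stabilizers are generated by complex reflections. One half of this has a symplectic counterpart: Verbitsky \cite{Ver00} showed that a symplectic quotient can only have a symplectic resolution if all stabilizers are generated by symplectic reflections. We call this condition the \emph{Steinberg property}.

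For linear actions the other half fails badly. Bellamy, Schmitt and Thiel \cite{BST23} proved that \emph{every} finite symplectic reflection group has the Steinberg property, while very few of the corresponding quotients have a resolution; see \cite{BS16} and \cite[Section 6]{BST23}. The linear quotients are, however, the local models for quotients of compact manifolds, which have been studied since the work of Beauville \cite{Bea83} and Fujiki \cite{Fuj83} as a source of hyperk\"ahler manifolds. One would like to know when these admit a resolution.

We show that in the compact case Verbitsky's condition is the only obstruction.

\begin{theorem}\label{thm:main}
Let $M$ be a compact K\"ahler manifold with a holomorphic symplectic form, and let $G$ be a finite group of symplectic automorphisms of $M$. The following are equivalent.
\begin{enumerate}[(i)]
\item The quotient $M/G$ admits a symplectic resolution.
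\item For each $x\in M$, the stabilizer $G_x\leq\Sp(T_xM)$ is generated by symplectic reflections.
\end{enumerate}
In this case each $G_x$ is a product of symmetric groups, wreath products $K\wr\fS_m$ with $K\leq\SL_2(\C)$ and $m\geq1$, and copies of the group $Q_8\circ D_8\leq\Sp_4(\C)$ of order $32$.
\end{theorem}

Resolutions are understood to be projective morphisms. The proof in Section~\ref{sec:proof} uses the Beauville--Bogomolov decomposition to reduce to products of K3 surfaces, crystallographic groups and irreducible symplectic manifolds; see Propositions~\ref{prop:imprim}, \ref{prop:cryst} and~\ref{prop:ihs}. Two four-dimensional cases need longer fixed point counts, which are carried out in Section~\ref{sec:four}.

Irreducible symplectic manifolds are not classified, so they call for a general argument. It is provided by the next result, proved in Section~\ref{sec:ihs}. A \emph{reflection} of $M$ is a symplectic automorphism of finite order with a fixed component of codimension two, called a \emph{mirror}.

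\begin{theorem}\label{thm:ihs}
Let $M$ be an irreducible symplectic manifold of dimension $2n\geq4$, and let $s$ be a reflection of $M$.
\begin{enumerate}[(i)]
\item The order of $s$ is $2$ or $3$. Its fixed locus consists of one mirror $F$ and finitely many points, and the pair $(M,F)$ is $(n-1)$-connected. In particular, $s$ acts trivially on $H^i(M,\mathbb Z)$ for $i<n$.
\item If $n\geq3$, then $s$ has order $2$, and the product of any two reflections has order at most $3$.
\item If $n\geq5$, then any two reflections commute.
\end{enumerate}
\end{theorem}

Earlier work concerns particular manifolds or particular actions. Quotients of tori are studied in \cite{AW10}, and quotients of products of two surfaces in \cite{Fuj83,Men22}. Fixed loci of symplectic involutions on manifolds of $\mathrm{K3}^{[n]}$ and Kummer type are described in \cite{KMO22}. The closest result is that of Bertini, Grossi, Mauri and Mazzon \cite{BGMM25}, who determine the resolvable quotients of Hilbert schemes and generalised Kummer varieties by automorphisms induced from the surface. They recover the examples of \cite{Fuj83,Kaw09,Flo24}.

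\begin{remark}
The proof does not use the classification of linear quotients with a symplectic resolution. In each case we show that an element of $G$ would otherwise have more fixed points than the mirrors can account for.
\end{remark}

\begin{remark}
Reflections of order $3$ exist for $n=2$ \cite{Kaw09}, and reflections of order $2$ exist for $n=3$ \cite{Flo24}. We do not know whether an irreducible symplectic manifold with $n\geq4$ can have a reflection at all.
\end{remark}

In Section~\ref{sec:app} we record some consequences. One is that the theorem of \cite{BST23} fails for most crystallographic groups; compare \cite{PS19} for the complex case.

\section{Preliminaries}\label{sec:prelim}

We write $C_m$ for a cyclic group, $D_8$ for the dihedral group of order $8$, $Q_{4m}$ for a binary dihedral group and $T_{24}$ for the binary tetrahedral group. Complex reflection groups are named as in \cite{ST54} and the remaining symplectic reflection groups as in \cite{Coh80}. The centralizer of $g$ is $C(g)$.

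A finite subgroup of $\Sp(V)$ preserves a quaternionic Hermitian structure on $V$. The \emph{root line} of a symplectic reflection is the quaternionic line orthogonal to its fixed space. ``Irreducible'' means symplectically irreducible. A reflection group is the product of its irreducible factors.

\subsection{Fixed points}
We use the holomorphic Lefschetz formula throughout. The Lefschetz number of a symplectic automorphism $g$ of an irreducible symplectic manifold of dimension $2n$ is $n+1$. An isolated fixed point contributes $1/\det(1-g)$. A fixed surface $W$ is a K3 surface or a torus, so $\chi=\chi(\cO_W)$ is $2$ or $0$. We need the following contributions of $W$:
\begin{equation}\label{eq:lef}
\frac{\chi}{4}+\frac{\mu}{16},\qquad \frac{\chi}{3}+\frac{\mu}{6},\qquad \frac{\chi}{9}+\frac{4\mu}{27}.
\end{equation}
The first is for an involution whose normal bundle $N$ has rank two, with $\mu=\int_Wc_2(N)$. The second and third are for $g$ of order $3$ with normal bundle $L\oplus L^{-1}$ and $(L\oplus L^{-1})^{\oplus2}$ respectively. Here $g$ acts by $e^{2\pi i/3}$ on $L$, and $\mu=-\int_Wc_1(L)^2$.

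We also need some facts on finite symplectic groups acting on a K3 surface.
\begin{enumerate}[(K1)]
\item Elements have order at most $8$. Those of order $2,3,4,6$ have $8,6,4,2$ fixed points, and this is their trace on the total cohomology. The groups $C_3^3$ and $C_4\times C_2^2$ do not occur \cite{Nik79}.
\item The order of the group is not divisible by $576$ \cite{Muk88}.
\item The stabilizer of a point is cyclic, $Q_8$, $Q_{12}$, $Q_{16}$ or $T_{24}$ \cite{Xia96}.
\end{enumerate}
On a two-dimensional torus, stabilizers have integral traces, so they also satisfy (K3). There an element of order $2$ or $3$ which is not a translation has $16$ or $9$ fixed points.

\subsection{Linear groups in dimension four}\label{subsec:dim4}
Let $\dim V=4$. The compact symplectic group of $V$ is $\mathrm{Spin}(5)$. Quaternionic lines correspond to unit vectors $a\in\R^5$, and $-a$ corresponds to the orthogonal line. We call $a$ the \emph{direction} of a reflection with that root line. A reflection with non-trivial eigenvalues $\zeta^{\pm1}$ fixes its direction $a$ and has eigenvalues $\zeta^{\pm1}$ on $a^\perp$.

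Every involution other than $-1$ is a reflection $s_a$, and $s_{-a}=-s_a$. It acts on $\R^5$ as minus the orthogonal reflection in $a$. Hence, in a finite group, the vectors $\pm a$ coming from a conjugation-invariant set of reflections of order $2$ form a root system, possibly non-crystallographic. If $a$ and $b$ make an angle $\psi$, then $s_as_b$ has eigenvalues $e^{\pm i\psi}$, each twice.

\begin{lemma}\label{lem:dim4}
Let $H\leq\Sp_4(\C)$ be a finite symplectic reflection group.
\begin{enumerate}[(i)]
\item If $H$ is irreducible and $-1\notin H$, then the involutions of $H$ generate a group $G(m,m,2)$ with $m\geq3$ odd.
\item If some $g\in H$ has eigenvalues $-1,-1,i,-i$, then $H$ contains a reflection of order $4$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $|H|$ were odd, the constituents of $V$ would have odd degree and the non-trivial ones would come in dual pairs. Then $H$ would be abelian, hence reducible. A unique involution would be a central reflection, and again $H$ would be reducible. Since $-1\notin H$, all products $s_as_b$ have odd order. The root system therefore has no two orthogonal roots, so it is dihedral of odd type.

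(ii) This is clear if $-1\in H$ or if $H$ is reducible. Otherwise $g$ normalises the group in (i). Comparing eigenvalues, $g$ conjugates a rotation $r\neq1$ to $r^{\pm1}$. So the involution $g^2$ commutes with $r$, which is absurd.
\end{proof}

\section{Reflections of irreducible symplectic manifolds}\label{sec:ihs}

In this section $(M,\sigma)$ is irreducible symplectic of dimension $2n\geq4$, and all reflections lie in a finite symplectic group $G$. Fix a $G$-invariant hyperk\"ahler metric. Components of fixed loci are then totally geodesic hyperk\"ahler submanifolds. We use the same symbol for a submanifold and its cohomology class.

Let $\Pi\colon\Omega^p\to\Omega^{p-2}$ be contraction with the Poisson bivector, and let $\eta$ be a positive multiple of $\bar\sigma$. For $x\in H^{2k,2k}(M)$ with $k\leq n$, define the \emph{degree} $\dg x$ by
\[\tfrac1{k!}\Pi^kx=\dg x\,\eta^k\quad\text{in } H^{2k}(M,\cO).\]
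Up to a positive constant, $\dg x$ is $\int x(\sigma\bar\sigma)^{n-k}/\int(\sigma\bar\sigma)^n$. In particular, symplectic submanifolds have positive degree.

\subsection{Intersections of mirrors}
Mirrors behave like hypersurfaces in a projective space of dimension $n$. The first statement is proved in the manner of Andreotti--Frankel and Bott.

\begin{proposition}\label{prop:lefschetz}
Let $F$ be a mirror and let $Z\not\subset F$ be a component of the fixed locus of a subgroup of $G$, with $\dim Z=2m>0$. Then $Z\cap F$ is non-empty, and the pair $(Z,Z\cap F)$ is $(m-1)$-connected.
\end{proposition}
\begin{proof}
Recall from \cite{AV06} that the $(0,2)$-forms $\alpha$ with $J\bar\alpha=\alpha$ correspond to quaternionic Hermitian forms. Up to positive constants, $\eta$ corresponds to the metric, and $\bar\partial\bar\partial_J\phi$ to the average of the Hessian of $\phi$ over the unit quaternions.

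Apply $\Pi$ to the current of integration over $F$. The result is a $\bar\partial$-closed $(0,2)$-current $\alpha$ of class $\dg F\eta$. It corresponds to the metric of the normal bundle times the volume measure $\delta_F$. Thus $J\bar\alpha=\alpha$, and $\alpha$ is also $\bar\partial_J$-closed. The $\bar\partial\bar\partial_J$-lemma \cite{Ver96} gives a real distribution $\phi$ with
\[\bar\partial\bar\partial_J\phi=\dg F\eta-\alpha.\]
Taking traces, $\tr\operatorname{Hess}\phi=a-b\,\delta_F$ with constants $a,b>0$. So $\phi$ is smooth outside $F$ and tends to $+\infty$ along $F$. Outside $F$, its Hessian has positive trace on every quaternionic line. This remains true on $Z$, which is totally geodesic.

A real subspace of $\mathbb H^m$ of codimension less than $m$ contains a quaternionic line. Hence the Hessian of $-\phi$ on $Z\setminus F$ has at least $m$ negative eigenvalues everywhere. Perturbing $-\phi$ to a Morse function, we see that $Z$ is obtained from arbitrarily small neighbourhoods of $Z\cap F$ by attaching cells of dimension at least $m$.
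\end{proof}

The second statement is an analogue of B\'ezout's Theorem.

\begin{lemma}\label{lem:bezout}
Suppose that mirrors $F_1,\dots,F_k$, $k\leq n$, meet transversally in components $W_j$. Let $\gamma_j$ be the quaternionic Gram determinant of unit root vectors at a point of $W_j$. Then
\[\dg{F_1}\cdots\dg{F_k}=\sum_j\dg{W_j}/\gamma_j.\]
For two mirrors whose root lines make an angle $\theta$, we have $\gamma_j=\sin^2\theta$.
\end{lemma}
\begin{proof}
Let $W$ be a submanifold with local equations $z_1,\dots,z_{2k}$. Its class lifts to $H^{2k}_W(M,\Omega^{2k})=H^0(\mathcal H^{2k}_W(\Omega^{2k}))$, where it is given locally by $dz_1\cdots dz_{2k}/z_1\cdots z_{2k}$. Applying $\Pi^k/k!$ gives
\[\alpha_W=\frac{\operatorname{Pf}(\{z_i,z_j\})}{z_1\cdots z_{2k}}\in H^{2k}_W(M,\cO),\]
which maps to $\dg W\eta^k$. Only the restriction of the numerator to $W$ matters. Hence $\alpha_{F_1}\cdots\alpha_{F_k}=\sum_j\alpha_{W_j}/\gamma_j$, where $\gamma_j=\operatorname{Pf}(\{z_i,z_l\})/\prod_i\{z_{2i-1},z_{2i}\}$ on $W_j$. This ratio is the Gram determinant.
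\end{proof}

\subsection{Fujiki relations}
Let $Y\to M/H$ be a crepant partial resolution which is a K\"ahler orbifold, where $H\leq G$. The degree is defined on $Y$ in the same way, and it extends the degree on $H^*(M)^H$. We need a variant of Fujiki's relations. The method of contracting with the bivector is that of \cite{HS01,Nie03}.

\begin{lemma}\label{lem:wick}
Let $c$ be $1$ or $c_2(Y)$, and let $x\in H^{2,2}(Y)$. There is a quadratic form $\tau_x$ on $H^{1,1}(Y)$ such that, for $e\in H^{1,1}(Y)$,
\[\dg{c\exp e}=\dg c\exp\tfrac12\dg{e^2},\qquad
\dg{cx\exp e}=\big(\dg{cx}+\tfrac12\dg c\,\tau_x(e)\big)\exp\tfrac12\dg{e^2}.\]
These are identities between the terms of even order in $e$ and of cohomological degree at most $4n$.
\end{lemma}
\begin{proof}
The commutator $D=[\Pi,e]$ is contraction with the class in $H^1(T_Y)$ corresponding to $e$. It is a derivation, it commutes with $\Pi$, and $[D,e]=\dg{e^2}\eta$. Therefore
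\[\exp(\Pi)\exp(e)=\exp(e)\exp\big(\tfrac12\dg{e^2}\eta\big)\exp(\Pi)\exp(D).\]
Chern classes keep their Hodge type under first order deformations, so $Dc=0$. Moreover $D^3x=0$, and $D^2x=\tau_x(e)\eta^2$ defines $\tau_x$. Apply the operator identity to $c$ and to $cx$, and project to $H^*(Y,\cO)$.
\end{proof}

Suppose that $H$ is generated by one reflection of order $2$, or by two commuting ones, with mirrors $F_i$. Blow up the $F_i$, with exceptional divisors $E_i$, and let $Y$ be the quotient by $H$. The normal bundles have $c_1=0$, so the blow-up and ramification formulae give
\begin{equation}\label{eq:c2}
F_i=-E_i^2,\qquad c_2(Y)=c_2(M)+3\textstyle\sum_iF_i.
\end{equation}
For a single mirror $F$ of order $2$, Lemma~\ref{lem:wick} now yields
\begin{equation}\label{eq:self}
\dg{F^2}=3\dg F^2,\qquad\dg{c_2(M)F}=\dg{c_2(M)}\dg F-6\dg F^2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ihs}]
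By Proposition~\ref{prop:lefschetz}, the pair $(M,F)$ is $(n-1)$-connected, and any other fixed component of positive dimension would meet $F$. For $i<n$ the restriction $H^i(M,\mathbb Z)\to H^i(F,\mathbb Z)$ is injective, so $s$ acts trivially on $H^i(M,\mathbb Z)$.

Let $s$ have order $m\geq3$. Resolving $M/\langle s\rangle$ along $F$ gives an orbifold $Y$ with a chain of exceptional divisors $E_1,\dots,E_{m-1}$. The matrix $\dg{E_iE_j}$ is $-m\dg F$ times the Cartan matrix, so it is definite. By Lemma~\ref{lem:wick}, the degree of a homogeneous polynomial in the $E_i$ is, up to sign, its mean with respect to a Gaussian measure. Hence $\dg{P^2}\neq0$ for every non-zero real homogeneous polynomial $P$ in the $E_i$ of degree at most $n$.

For $m\geq4$ this contradicts $E_1E_3=0$. For $m=3$, the intersection $E_1\cap E_2\cong F$ has trivial canonical class. Adjunction gives $E_1E_2(E_1+E_2)=0$, so $n=2$.

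Let $n\geq3$. Reflections act trivially on $H^2$, so they generate a finite group. Suppose that two of them generate a dihedral group with mirrors $F_0,\dots,F_{r-1}$, where $r\geq3$. By Proposition~\ref{prop:lefschetz} the pairwise intersections are non-empty and connected, so they all coincide. Number the mirrors so that consecutive ones make the angle $\pi/r$. As $F_j$ and $F_{j+2}$ are conjugate, Lemma~\ref{lem:bezout} gives
\[\dg{F_0}\dg{F_1}\sin^2\frac\pi r=\dg{F_0}^2\sin^2\frac{2\pi}r=\dg{F_1}^2\sin^2\frac{2\pi}r.\]
Thus $r=3$, and $\dg{F_0F_1}=\frac34\dg{F_0}^2$. If $n\geq5$, reflections act trivially on $H^4$, so $F_0$ and $F_1$ have the same class. This contradicts \eqref{eq:self}.
\end{proof}

\section{Proof of the theorem}\label{sec:proof}

The implication (i)$\Rightarrow$(ii) is local and is Verbitsky's Theorem \cite{Ver00}. Assume (ii), and choose a $G$-invariant Ricci-flat K\"ahler metric. By \cite{Bea83}, the universal cover of $M$ is the product of a flat space and irreducible symplectic manifolds. The group $\widetilde G$ of all lifts of elements of $G$ permutes the factors, and contains a lattice of translations of the flat factor with finite index.

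A reflection in $\widetilde G$ either moves only the flat factor, or moves only one irreducible factor, or exchanges two K3 surfaces. So the universal cover splits as $V_0\times\prod_jP_j$, and the subgroup generated by reflections splits as $\prod_j\Gamma_j$. It acts trivially on $V_0$, and each pair $(P,\Gamma)=(P_j,\Gamma_j)$ is of one of the following kinds.
\begin{enumerate}[(a)]
\item $P=S^n$ for a K3 surface $S$, and $\Gamma$ is finite and transitive on the factors.
\item $P=V$ is a vector space, and $\Gamma$ is crystallographic with irreducible point group. It is cocompact because it contains the commutators of reflections and translations.
\item $P$ is irreducible symplectic, and $\Gamma$ is finite.
\end{enumerate}
By (ii), the stabilizers in $\widetilde G$ are the products of the stabilizers in the $\Gamma_j$, and each $\Gamma_j$ has the Steinberg property. We determine these stabilizers, and then construct the resolution. We may assume $\dim P=2n\geq4$.

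\subsection{Imprimitive groups}\label{subsec:imprim}
Here we treat (a), together with those groups in (b) whose point group permutes $n$ orthogonal quaternionic lines. So $P=S^n$, where $S$ is a K3 surface or $\C^2$. A reflection either moves a single factor, in which case we call it \emph{axial}, or has the form $(x_i,x_j)\mapsto(\varphi x_j,\varphi^{-1}x_i)$. Using $n-1$ reflections of the second kind to identify the factors, we may assume $\fS_n\leq\Gamma$. Put
\[N=\{\varphi\mid(\varphi,1,\dots,1)\in\Gamma\},\qquad\Sigma=S/N.\]
As in the linear case \cite{BS16}, we study the action of $\Gamma/N^n$ on $\Sigma^n$.

Suppose that $\Sigma$ is a K3 surface with rational double points, and let $A=\Delta/N$ be a finite symplectic group acting on it. For $1\neq a\in A$, the Lefschetz formula reads
\begin{equation}\label{eq:orblef}
\sum_{p\in\Fix(a)}f_p(a)=2.
\end{equation}
Here $f_p(a)$ is the mean of $1/(2-\tr g)$ over the lifts $g$ of $a$ to the stabilizer $\Delta_p$ of a point above $p$. These lifts have order at most $8$, so $f_p(a)<2$.

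\begin{proposition}\label{prop:imprim}
Let $n\geq3$. Then $\Gamma=N\wr\fS_n$, unless $S=\C^2$, $n=3$ and the point group is $G(2,2,3)\cong\fS_4$.
\end{proposition}
\begin{proof}
Let $\Delta=\{\varphi\mid(\varphi,\varphi^{-1},1,\dots,1)\in\Gamma\}$. Conjugating one reflection by another shows that $\Delta$ is a group. It contains $N$. The commutator of $(\varphi,\varphi^{-1},1,\dots)$ and $(\psi,1,\psi^{-1},\dots)$ shows that $[\Delta,\Delta]\leq N$. Hence $A=\Delta/N$ is abelian, and $\Gamma$ consists of the elements of $\Delta\wr\fS_n$ with $\varphi_1\cdots\varphi_n\in N$. If $S=\C^2$, then $\Delta$ is crystallographic with non-trivial point group, so $A$ is finite in all cases.

Apply the Steinberg property at a point whose coordinates lie in distinct $\Delta$-orbits. We obtain:
\begin{quote}
$(*)$ if $p_1,\dots,p_k\in\Sigma$, $k\leq n$, lie in distinct $A$-orbits, $a_i\in A_{p_i}$ and $a_1\cdots a_k=1$, then all $a_i$ are trivial.
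\end{quote}
In particular, the fixed points of any $a\neq1$ lie in one orbit. Since $A$ is abelian, stabilizers are constant along orbits.

Suppose that $\Sigma$ is a possibly singular K3 surface and $A\neq1$. Every element has a fixed point. Applying $(*)$ to $a$, $b$ and $(ab)^{-1}$, we see that all non-trivial elements have the same orbit of fixed points. This orbit is a single point, contradicting \eqref{eq:orblef}.

Otherwise $\Sigma$ is a torus, and $A$ has point group $C_m$ with $m\in\{2,3,4,6\}$. The translations in $A$ commute with the point group, so their number is at most $16,9,4,1$ respectively. For $m=4,6$, the $16$ fixed points of an element with linear part $-1$ cannot form one orbit. For $m=2,3$ there must be $16$ or $9$ translations.

Let $a\in A$ have non-trivial linear part, and let $t,t'$ be distinct non-trivial translations. Distinct elements with the same linear part have their fixed points in distinct orbits. If $m=3$, then $a,at,at^{-1}$ violate $(*)$. If $m=2$ and $n\geq4$, then $a,at,at',att'$ do. So $m=2$ and $n=3$.
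\end{proof}

For $n=2$ there is one further possibility. The proof is given in Section~\ref{subsec:two}.

\begin{lemma}\label{lem:two}
Let $n=2$. If $S=\C^2$, assume that $\Gamma$ contains an axial reflection. Then one of the following holds.
\begin{enumerate}[(i)]
\item $\Gamma=N\wr\fS_2$.
\item $\Gamma/N^2=A\times\fS_2$, where $A=\Delta/N\cong C_2^4$ acts diagonally on $\Sigma^2$. Each $a\neq1$ has one orbit of fixed points, and at these $(\Delta_p,N_p)$ is $(C_2,1)$ or $(Q_8,C_2)$.
\end{enumerate}
\end{lemma}

In case (ii), the irreducible four-dimensional stabilizers lie over the points $(p,ap)$ with $p$ singular. They are $N_p\wr\fS_2$ if $A_p=1$, and $Q_8\circ D_8$ otherwise.

\subsection{Crystallographic groups}
Let $\Gamma$ be as in (b), with translation lattice $\Lambda$ and point group $\bar\Gamma$. Then $\bar\Gamma$ acts on the torus $T=V/\Lambda$. Since $\Lambda\otimes\C\cong V\oplus V$, characteristic polynomials on $V$ are integral. An element $g$ without eigenvalue $1$ has $\det_V(1-g)^2$ fixed points on $T$. Root lines and directions refer to the reflections of $\Gamma$.

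\begin{lemma}\label{lem:cryst4}
Let $\dim V=4$. Then $\bar\Gamma=\fS_3$, or the direction of some reflection spans a $\bar\Gamma$-invariant line in $\R^5$. In the second case Lemma~\ref{lem:two} applies, and all reflections of order greater than $2$ are axial.
\end{lemma}
\begin{proof}
Suppose that $g\in\bar\Gamma$ has order $5$. It has four distinct primitive eigenvalues, so $g$ has $25$ fixed points, of which at most one is fixed by $-1$. Hence $g$ lies in a stabilizer $H$ with $-1\notin H$. There are no reflections of order $5$, so $H$ is irreducible. By Lemma~\ref{lem:dim4} and integrality, $g$ normalises a group $G(3,3,2)$, and therefore centralises it. Then $g$ has double eigenvalues, a contradiction. So $5$ does not divide $|\bar\Gamma|$, and $\R^5$ is a reducible representation.

If $-1\in\bar\Gamma$, each of its $256$ fixed points lies on a mirror. A reflection $r$ of order $3$ fixes at most $16$ of them, since $-r$ has $16$ fixed points. The same bound holds for an involution $s_a$ which inverts an element of order $3$ without eigenvalue $1$, because $s_a$ then acts semilinearly on $T[2]\cong\mathbb F_4^4$. Moreover, $s_a$ and $s_{-a}$ fix the same points among the $256$.

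Assume that the conclusion fails, and first that all reflections have order $2$. By integrality their directions give a simply laced root system. It has no component $A_1$, and the order of its Weyl group is prime to $5$. So its components have type $A_2$, $A_3$ or $D_4$, and there are at most $12$ pairs $\pm a$. Lemma~\ref{lem:dim4} gives $-1\in\bar\Gamma$. But $12\cdot16<256$.

Now let some reflection have order greater than $2$. Its only invariant line is spanned by its direction. So $\R^5=\R^2\oplus\R^3$ with both summands irreducible. Every direction lies in one summand, and those in $\R^2$ belong to reflections of order $2$. The reflections with direction in $\R^3$ commute with $\mathrm{SO}(2)$. They therefore generate a complex reflection group, which is primitive and so is one of $G_4,\dots,G_{15}$.

The groups $G_6$ and $G_7$ have an element with trace $\sqrt3$ on $V$. The groups $G_9$, $G_{10}$, $G_{11}$, $G_{14}$, $G_{15}$ have an eigenvalue of order $24$. The groups $G_{12}$ and $G_{13}$ have only reflections of order $2$. This leaves $G_4$, $G_5$ and $G_8$.

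For $G_4$ and $G_5$ there are at most eight directions in $\R^3$, all for reflections of order $3$. The directions in $\R^2$ are invariant under rotation by $2\pi/3$, so by integrality they lie on a regular hexagon. But $(8+3)\cdot16<256$.

For $G_8$, the directions in $\R^2$ lie on a square. So any two directions are orthogonal or opposite, and all reflections have even order. Every stabilizer of a point on two mirrors thus contains $-1$. But an element of order $3$ in $G_8$ has $81$ isolated fixed points, and only one is fixed by $-1$.
\end{proof}

\begin{proposition}\label{prop:cryst}
Let $n\geq3$. Then $\bar\Gamma=\fS_{n+1}$ or $\Gamma=N\wr\fS_n$.
\end{proposition}
\begin{proof}
For a subspace $U$ spanned by root lines, let $\Gamma_U$ be generated by the reflections with root line in $U$. It is crystallographic on $U$. Looking at points with generic component in $U^\perp$, we see that it has the Steinberg property.

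If some reflection has order greater than $2$, Lemma~\ref{lem:cryst4} shows that distinct root lines of its conjugates are orthogonal. Then Proposition~\ref{prop:imprim} applies. So assume that all reflections have order $2$.

Let $n=3$. By \cite{ST54,Coh80}, a primitive group is one of $G_{23},\dots,G_{27}$, $W(Q)$, $W(R)$. The groups $G_{25}$ and $G_{26}$ are not generated by reflections of order $2$. The groups $G_{23}$, $G_{27}$ and $W(R)$ contain $G(5,5,2)$, which is not integral; see \cite[Section 7]{BST23} for $W(R)$. The remaining groups $G_{24}$ and $W(Q)$ both contain $-1$ and an element $g$ of order $7$.

By integrality, any stabilizer containing $g$ is irreducible and primitive. So it is again one of these two groups, and contains $-1$. This is impossible, as $g$ has $49$ fixed points and $-g$ has one. Hence $\bar\Gamma$ is imprimitive, and by Proposition~\ref{prop:imprim} it is the real reflection group of type $A_3$ or $B_3$.

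We claim that $\bar\Gamma$ is real for all $n\geq3$. Let $\Psi$ be an irreducible system of root vectors with real inner products, closed under its reflections. Let $b$ be a further root vector, not orthogonal to $\Psi$. Join two elements of $\Psi\setminus b^\perp$ if they are not orthogonal. This graph is connected, since the span of a connected component is stable under all reflections of $\Psi$.

If $\alpha$ and $\alpha'$ are joined, then $\alpha,\alpha',b$ lie in a six-dimensional $U$ with $\Gamma_U$ irreducible. By the case $n=3$, the inner products $(\alpha,b)$ and $(\alpha',b)$ are real multiples of each other. So we may rescale $b$ to have real inner products with all of $\Psi$. The claim follows by induction.

Thus $\bar\Gamma$ is a Weyl group. All its reflections come from $\Gamma$, being conjugate to generators. Proposition~\ref{prop:imprim} excludes a subgroup $\Gamma_U$ of type $D_4$, hence types $D_n$ and $E_n$. It also settles type $B_n$.

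In type $F_4$, take $U$ of type $B_2$. It lies in a subspace of type $B_3$, so $\Gamma_U=N\wr\fS_2$, where $N$ has point group $\pm1$ and the short roots are axial. This group has $16$ classes of axial reflections and one class of others. But $U$ also lies in a subspace of type $C_3$, which gives the same description with the long roots axial. This is a contradiction.
\end{proof}

\subsection{Irreducible symplectic manifolds}

\begin{proposition}\label{prop:ihs}
In case (c), every stabilizer is a product of symmetric groups and cyclic subgroups of $\SL_2(\C)$.
\end{proposition}
\begin{proof}
For $n=2$ see Section~\ref{subsec:fourfolds}. For $n\geq5$ this follows from Theorem~\ref{thm:ihs}. Let $n\in\{3,4\}$. All reflections have order $2$, and products of two have order at most $3$. By \cite{ST54,Coh80} and the tables in \cite[Section 7]{BST23}, an irreducible factor of a stabilizer is then a symmetric group, $G(3,3,3)$, $G(3,3,4)$, $W(D_4)$ or $W(S_1)$. The last group contains $W(D_4)$. By Proposition~\ref{prop:lefschetz}, any $n$ mirrors meet, and the intersection of fewer than $n$ mirrors is connected.

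\emph{The case $n=3$.} Suppose that $H=G(3,3,3)$ is a stabilizer, and let $z$ generate its centre. Assume first that $z=tt'$ for reflections $t,t'$. A reflection $s\in H$ commutes with $z$, and the mirrors of $s,t,t'$ meet. In each possible stabilizer, a reflection commuting with $tt'$ commutes with $t$. So $t$ centralises $H$, although it inverts $z$. Hence $z$ is not such a product, and every fixed point of $z$ has stabilizer $G(3,3,3)$ with centre $\langle z\rangle$.

The Lefschetz formula gives $4\cdot27=108$ such points, each on nine mirrors. Let $s$ be a reflection whose mirror $F$ contains one of them. The fixed points of $sz$ are those of $z$ on $F$. Each contributes $1/9$, so there are $36$. Hence there are $108\cdot9/36=27$ such mirrors. The $26$ other than $F$ meet $F$ in pairs, so at most $13$ of the resulting surfaces contain a fixed point of $z$. Each of these contains at most $9$. But each of the $36$ points lies on four of them, and $4\cdot36>13\cdot9$.

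\emph{The case $n=4$: the groups $W(D_4)$ and $G(3,3,4)$.} All reflections in such a group are conjugate. Scale $\eta$ so that their mirrors have degree $1$. Let $1/v$ be the degree of a point, and put $\kappa=\dg{c_2(P)}$.

Let $F_1,F_2$ be mirrors of commuting reflections. Let $F_0$ be a third mirror, whose reflection fails to commute with exactly $\nu\in\{0,1,2\}$ of these. Then $W=F_0\cap F_1\cap F_2$ is a connected surface, with Euler number $e_\nu\in\{0,24\}$. By Lemma~\ref{lem:bezout}, $\tau_i=\dg{F_0F_i}-1$ is $0$ or $-\frac14$, and $\tau=\tau_1+\tau_2=-\nu/4$.

We use the orbifold $Y$ of \eqref{eq:c2}. By \eqref{eq:self}, $\dg{c_2(Y)}=\kappa+6$ and $\dg{c_2(Y)F_0}=\kappa+3\tau$. Apply Lemma~\ref{lem:wick}, taking for $x$ the average of $F_0$ under the two reflections. It gives
\[\dg{F_iW}=3(1+\tau+\tau_i)\quad(i=1,2),\qquad\dg{c_2(Y)W}=\kappa+3\tau+\tau(\kappa+6).\]
Hence $\dg{c_2(P)W}=(1+\tau)(\kappa-18)$. We have $\dg{F_0W}=3$ if $\nu=0$. We have $\dg{F_0W}=\dg{F_iW}$ if $\tau_i\neq0$, as the two normal bundles are then isomorphic on $W$. Since $c_2(W)$ is the restriction of $c_2(P)-F_0-F_1-F_2$, we find
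\[e_0=v(\kappa-27),\qquad e_1=\tfrac34v(\kappa-25),\qquad e_2=\tfrac12v\big(\kappa-\tfrac{45}2\big).\]

In $W(D_4)$ both $\nu=0$ and $\nu=2$ occur, so $\frac92v=2e_2-e_0\in\{24,48\}$. But by Lemma~\ref{lem:bezout}, four orthogonal mirrors meet in $v$ points, so $v$ is an integer. In $G(3,3,4)$ both $\nu=1$ and $\nu=2$ occur, so $\frac52v=2e_2-\frac43e_1\in\{16,48\}$. But the four standard generators have Gram determinant $\frac3{16}$, so $\frac3{16}v$ is an integer. Both cases are impossible.

\emph{The case $n=4$: the group $G(3,3,3)$.} Let $H=G(3,3,3)$ be a factor of a stabilizer, with centre $\langle z\rangle$, and let $W$ be the surface in which its mirrors meet. Stabilizers on $W$ are now $H$ or $H\times C_2$, and every mirror meets $W$. So every reflection outside $H$ centralises $H$, and $z$ commutes with all reflections. It follows that any other component of $\Fix(z)$ is a surface $W'$ belonging to another group $H'\cong G(3,3,3)$, which shares no reflection with $H$.

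Let $s\in H$ be a reflection with mirror $F$, and let $Z$ be the intersection of $F$ with a second mirror of $H$. Stabilizers on $W'$ are $H'$ or $H'\times C_2$. Hence $Z\cap W'=\emptyset$, and $F\cap W'$ is the fixed locus of $s$ on $W'$, which has $8$ or $16$ points. So the number $p$ of isolated fixed points of $z$ on $F$ is divisible by $8$.

By Proposition~\ref{prop:lefschetz}, $F$ is irreducible symplectic and $Z$ is simply connected. The Lefschetz numbers of $z$ on $F$ and $Z$ are therefore $4$ and some $l\in\{3,4\}$. The normal bundle of $W$ in $P$ is the sum of the reflection representation of $H$ tensored with a line bundle, and its dual. So \eqref{eq:lef} gives
\[l=\frac\chi3+\frac\mu6,\qquad4=\frac\chi9+\frac{4\mu}{27}+\frac p{27}.\]
Thus $p=108-24l+5\chi$, which is $4$ or $6$ modulo $8$. This is a contradiction.
\end{proof}

\subsection{The resolution}
We have shown that all stabilizers are as stated in Theorem~\ref{thm:main}. It remains to choose local resolutions which glue.

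The crepant divisors $E$ over $M/G$ lie over the images of mirrors. Give them positive rational weights $w_E$. There is at most one crepant model on which $-\sum w_EE$ is relatively ample, and its existence and smoothness are local questions. So it suffices to find $\widetilde G$-invariant weights for which each local model is smooth.

Over each mirror, take a multiple of the weights for which $-\sum w_EE$ has degree one on every exceptional curve of the transversal Kleinian singularity. We allow two multiples, a \emph{large} one and a much smaller one. The local models are as follows.
\begin{itemize}
\item For a Kleinian group or a symmetric group, either choice gives the minimal resolution or the Hilbert--Chow resolution.
\item For $K\wr\fS_m$, if the axial mirrors are large and the others small, we obtain the Hilbert scheme of the minimal resolution of $\C^2/K$.
\item For $Q_8\circ D_8$ there are five divisors. The model is smooth if no sum $\pm w_1\pm\dots\pm w_5$ vanishes \cite{BS13,DW17}, in particular for equal weights.
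\end{itemize}

For $\Gamma=N\wr\fS_n$, declare the axial mirrors large. In Lemma~\ref{lem:two}(ii), declare large the axial mirrors over the points $p$ with $A_p=1$. All other mirrors, in all factors, are small. Then every local model is smooth.

We make this choice for one factor in each $\widetilde G$-orbit, and must check that it is invariant under the normaliser of $\Gamma$. The decomposition $P=S^n$ is canonical if $S$ is a K3 surface, if $n\geq3$, or if some reflection has order greater than $2$. In the remaining case $n=2$ and $\Sigma$ is a Kummer surface with $16$ nodes. If no mirror is large, there is nothing to check. Otherwise $A$ is trivial or permutes the nodes simply transitively, and $\bar\Gamma$ has type $B_2$. One of its two classes of reflections lifts to a single class in $\Gamma$, and the other to at least $16$. So the normaliser cannot exchange them.

The proof of Theorem~\ref{thm:main} is complete, apart from the two cases in Section~\ref{sec:four}.

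\section{Applications}\label{sec:app}

\subsection{Parabolic subgroups of crystallographic groups}
Lemma~\ref{lem:cryst4}, Proposition~\ref{prop:cryst} and Theorem~\ref{thm:main} show how far the main theorem of \cite{BST23} extends to infinite groups.

\begin{corollary}
A crystallographic symplectic group $\Gamma$ on $V$ has the Steinberg property if and only if $V/\Gamma$ admits a symplectic resolution. If $\Gamma$ is generated by reflections, $\dim V\geq4$, and the point group is irreducible, primitive and not a symmetric group, then some parabolic subgroup of $\Gamma$ is not a symplectic reflection group.
\end{corollary}

\subsection{Quotients of irreducible symplectic manifolds}

\begin{corollary}
Let $M$ be irreducible symplectic of dimension $2n\geq6$, and suppose that $M/G$ admits a symplectic resolution. Then $G$ acts trivially on $H^i(M,\mathbb Z)$ for $i<n$. If $n\geq5$, then $G$ is an elementary abelian $2$-group.
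\end{corollary}
\begin{proof}
Every element has a fixed point by the Lefschetz formula, so $G$ is generated by reflections. Now apply Theorem~\ref{thm:ihs}.
\end{proof}

\section{Explicit results in dimension four}\label{sec:four}

\subsection{Products of two surfaces}\label{subsec:two}
We prove Lemma~\ref{lem:two}. By assumption, $\Sigma$ is a K3 surface with rational double points. Let $A\leq\Gamma/N^2$ be the subgroup preserving the two factors. It acts faithfully on each of them, say as $\Delta/N$ on the first. We write $\Fix_1$ and $\Fix_2$ for the two fixed loci. Let $D$ be the set of involutions in $\Gamma/N^2$ which exchange the factors, and let $D(a)$ consist of those which invert $a$. Thus $\tau\in D(a)$ if and only if $\tau$ and $\tau a$ lie in $D$.

Let $\widetilde\Sigma$ be the minimal resolution. For $B\leq A$, the lattice $H^2(\widetilde\Sigma)^B$ has three positive directions. Hence
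\begin{equation}\label{eq:orbits}
\#\{B\text{-orbits of singular points of }\Sigma\}\leq\rk H^2(\widetilde\Sigma)^B-3.
\end{equation}
The right hand side can be computed from (K1).

\subsubsection{Transitivity}
We claim that for $a\neq1$, $p\in\Fix_1(a)$ and $q\in\Fix_2(a)$, some element of $D(a)$ fixes $(p,q)$.

By the Steinberg property, the stabilizer of $(p,q)$ is generated by elements of $D$. It has the form $B\rtimes\langle\tau\rangle$ with $a\in B\leq A_p$. By (K3), $B$ is abelian or one of
\[\fS_3,\quad D_8,\quad\mathfrak A_4,\quad Q_8,\quad Q_{12},\quad Q_{16},\quad T_{24}.\]
Moreover, $B$ is generated by the elements which $\tau$ inverts. If $B$ is abelian, then $\tau$ inverts $B$. In the other cases, inspection of the automorphisms of order at most $2$ shows that the stabilizer is, respectively,
\[\fS_3\times C_2,\quad D_8\times C_2,\quad\fS_4,\quad G(4,2,2),\quad G(6,3,2),\quad G(8,4,2),\quad\GL_2(\mathbb F_3).\]
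In each of these, every element of $B$ is inverted by an involution outside $B$. This proves the claim.

A product of two elements of $D(a)$ centralises $a$. So the centralizer $C(a)\leq A$ is transitive on $\Fix_1(a)$. By \eqref{eq:orblef}, $f_p(a)=2/|\Fix_1(a)|$ is rational. Elements of order $5$, $7$ or $8$ can only fix smooth points, where $f_p$ is irrational. So they do not occur.

\subsubsection{Elements of order three}
An element $a$ of order $3$ fixes either six smooth points, with $f_p=\frac13$, or three singular points, with $f_p=\frac23$. By transitivity, $|C(a)|$ is $9$, $18$ or $36$. So a Sylow $3$-subgroup $B$ is $C_3^2$. No point is fixed by all of $B$, and $\rk H^2(\widetilde\Sigma)^B=6$. By \eqref{eq:orbits}, one of the four subgroups $\langle a\rangle\leq B$ has six fixed points.

For any such $a$, the group $C(a)$ contains an involution $\iota$. The element $a\iota$ has two fixed points, with stabilizer $\langle a\iota\rangle$ in $C(a\iota)$. So $|C(a\iota)|=12$ for every such $\iota$. Hence $C(a)/\langle a\rangle$ has order $12$ and no element of order $4$ or $6$, so it is $\mathfrak A_4$. Thus $C(a)=K_a\rtimes B$, where $K_a$ is a Klein group on which $B$ acts with kernel $\langle a\rangle$.

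Now $\rk H^2(\widetilde\Sigma)^{C(a)}=4$, and the four subgroups of $B$ are not conjugate in $C(a)$. By \eqref{eq:orbits}, at least three of them have six fixed points. The group $A$ is solvable by Burnside's Theorem, and has abelian Sylow $3$-subgroups. So $B\,O_2(A)$ is normal, and $K_a=[K_a,B]$ lies in $O_2(A)$. The three groups $K_a$ are non-isomorphic simple $B$-modules, so $|O_2(A)|\geq64$. This contradicts (K2). Hence $A$ is a $2$-group of exponent at most $4$.

\subsubsection{Elements of order four}
Let $g$ have order $4$, and put $\iota=g^2$. The pair $(\Delta_p,N_p)=(Q_{12},C_3)$ would give $f_p(\iota)=\frac34$, which is impossible. By (K3), two possibilities remain.
\begin{itemize}
\item $g$ and $\iota$ fix $4$ and $8$ smooth points, with $A_p=C_4$ or $Q_8$.
\item $g$ and $\iota$ fix $2$ and $4$ nodes, with $A_p=C_4$ or $D_8$.
\end{itemize}
The group $C=C(g)$ has order $4|\Fix_1(g)|$. Fix $p\in\Fix_1(g)$. For each $q\in\Fix_2(g)$, at least four elements of $D(g)$ fix $(p,q)$. As $D(g)$ lies in one coset of $C$, it is a full coset $\tau C$. So $\tau$ inverts $C$, and $C$ is abelian.

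In the first case, $C=C_4^2$ by (K1). Every $c\in C$ of order $4$ has $C(c)=C$ and $D(c)=\tau C$. So every other coset of $C$ contains at most four elements of $D$. Now $D(\iota)\subset\tau C(\iota)$ and $|C(\iota)|=8|A_p|$.

If $A_p=C_4$, this gives $|D(\iota)|\leq20$. But besides the $16$ elements of $D(g)$, the set $D(\iota)$ contains two elements for each of the four points of $\Fix_2(\iota)\setminus\Fix_2(g)$. If $A_p=Q_8$, we get $|D(\iota)|\leq28$. But the three cyclic subgroups of order $4$ give three subsets of $D(\iota)$ of size $16$, meeting pairwise in at most four elements. Both are contradictions.

So every element of order $4$ is of the second kind. Call $\iota$ a \emph{square}, and let $s$ be the number of squares. Each square lies in exactly two cyclic groups of order $4$, and these are conjugate. Hence $s>1$, since otherwise $A/\langle\iota\rangle$ would be abelian. By (K1),
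\[\rk H^2(\widetilde\Sigma)^A=6-k,\qquad\text{where }s=1+k|A|/16.\]
Thus $k$ is a positive integer. By \eqref{eq:orbits} there are at most $3-k$ classes of squares, and each has size $|A|/16$ or $|A|/32$. So $k=1$, there are exactly two classes, and every singular point is fixed by a square. Moreover $(|A|,s)$ is $(16,2)$ or $(32,3)$.

Every involution now fixes eight smooth points, or four nodes with $A_p=C_4$ or $D_8$. By transitivity its centralizer has order at least $16$. If $|A|=16$, there are seven involutions, all central, so $A$ is abelian. This contradicts $|C|=8$. If $|A|=32$, there are $19$ involutions, so they generate $A$. Their centralizers have index at most $2$ and so contain all squares. The three squares are therefore central, although they form two classes. Hence $A$ is elementary abelian.

\subsubsection{Conclusion}
All elements of $D$ act on $A$ in the same way, and each $a$ is inverted by one of them. So $\Gamma/N^2=A\times\fS_2$, with $A$ acting diagonally. For $1\neq a\in A_p$ we have $|A|=2|A_p|/f_p(a)$, so $f_p$ is constant on $A_p\setminus\{1\}$. If $A\neq1$, then (K3) leaves three cases.
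\begin{itemize}
\item $|A|=4$ and $(\Delta_p,N_p)=(C_8,C_4)$ at all fixed points. Then $S/\Delta$ has three singularities of type $A_7$, too many for a K3 surface.
\item $|A|=8$ and all fixed points are singular, with $A_p=C_2$. They form seven orbits, whereas \eqref{eq:orbits} allows five.
\item $|A|=16$ and $(\Delta_p,N_p)$ is $(C_2,1)$ or $(Q_8,C_2)$ at all fixed points.
\end{itemize}
This proves Lemma~\ref{lem:two}.\qed

\subsection{Irreducible symplectic fourfolds}\label{subsec:fourfolds}
We prove Proposition~\ref{prop:ihs} for $n=2$. Lefschetz computations of a similar kind, for involutions and $b_2=23$, appear in \cite{Cam12}.

\subsubsection{Numerical types of reflections}
Scale $\eta$ so that a point has degree $1$, and put $\kappa=\dg{c_2(P)}$. Consider a reflection with mirror $F$ and $k$ isolated fixed points. Let $\delta=\dg F$ and $\mu=\int F^2$, and let $e\in\{0,24\}$ be the Euler number of $F$. We claim that
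\begin{align*}
\text{order }2:&\qquad\mu=3\delta^2,&&\kappa\delta=e+9\delta^2,&&k=48-e/3-\mu;\\
\text{order }3:&\qquad\mu=2\delta^2,&&\kappa\delta=e+10\delta^2,&&k=27-e/4-3\mu/2.
\end{align*}
The values of $k$ come from \eqref{eq:lef}, and the rest of the first line is \eqref{eq:self}.

For the second line, use the orbifold $Y$ from the proof of Theorem~\ref{thm:ihs}, on which a point has degree $3$. We have $\dg{E_1E_2}=3\delta$. We have $\dg{c_2(Y)}=\kappa+8\delta$, since the resolution raises the transversal orbifold Euler number from $\frac13$ to $3$. If $F$ has normal bundle $L\oplus L^{-1}$, then $E_1\cap E_2$ has normal bundle $L^3\oplus L^{-3}$. Lemma~\ref{lem:wick}, applied to $E_1^2E_2^2$ and $c_2(Y)E_1E_2$, gives $27\mu=54\delta^2$ and $e+9\mu=(\kappa+8\delta)\delta$, as claimed.

The Hitchin--Sawon formula \cite{HS01} reads $3\kappa^2=3024-e(P)$. By \cite{Gua01}, $e(P)=48+12b_2-3b_3$ is divisible by $12$. Moreover, either $(b_2,b_3)=(23,0)$ or $-120\leq e(P)\leq144$. Hence $\kappa^2/4$ is $225$ or an integer in $[240,262]$. Since $\mu>0$ and $k\geq0$ are integers, the only solutions are the following.
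\[\begin{array}{c|c|c|c|c}
\kappa^2/4&\text{order}&F&\delta^2&k\\\hline
225&2&\text{K3}&4&28\\
225&3&\text{torus}&9&0\\\hline
243&2&\text{K3}&4/3&36\\
243&2&\text{K3}&16/3&24\\
243&2&\text{torus}&12&12\\
243&3&\text{K3}&3&12\\\hline
242&3&\text{K3}&2&15\\
256&3&\text{K3}&4&9
\end{array}\]

For a reflection $\iota$ of order $2$, write $F_\iota$ for its mirror and $\Omega_\iota$ for its set of isolated fixed points. Any two mirrors meet. Distinct mirrors of commuting reflections meet in $\delta\delta'$ points, by Lemma~\ref{lem:bezout}. We make four observations.
\begin{enumerate}[(1)]
\item \emph{A product of two reflections of order $2$ has order $r\leq8$.} Indeed, a common point of the mirrors contributes $|1-\zeta|^{-4}$ to the Lefschetz number $3$, where $\zeta$ has order $r$. All contributions are totally positive, so $|1-e^{2\pi i/r}|^{-4}\leq3$.
\item \emph{A reflection of order $2$ does not invert one of order $3$.} This is seen at a common point of the mirrors.
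\item \emph{If $g^2=\iota$, then $g$ has no fixed point on $F_\iota$; so $F_\iota$ is a torus.} This follows from Lemma~\ref{lem:dim4}(ii), as there are no reflections of order $4$.
\item \emph{If $F_\iota$ is a K3 surface and $t\in C(\iota)$ has order $3$ and is not a reflection, then $t$ fixes exactly one point of $\Omega_\iota$.} The six fixed points of $\iota t$ on $F_\iota$ contribute $2$ in total, and each fixed point in $\Omega_\iota$ contributes $1$.
\end{enumerate}

\subsubsection{The cases $\kappa^2/4=242$ and $256$}
All reflections have order $3$. By \cite{ST54,Coh80}, an irreducible four-dimensional stabilizer would be $G_4$, $G_5$, $G_{20}$, $W(O_1)$ or $W(O_2)$. Each of these contains $G_4$. Two mirrors of $G_4$ meet with $\sin^2\theta=\frac23$, so Lemma~\ref{lem:bezout} would give $\delta^2\in\frac32\mathbb Z$. Hence all stabilizers are products of cyclic groups.

\subsubsection{Involutions}
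In the remaining cases every involution is a reflection. Otherwise it has $48$ isolated fixed points. The Lefschetz formula for $\Omega^1$ then gives $2a-b=12$, where $a$ and $b$ are its traces on $H^{1,1}$ and $H^{1,2}$. For $b_2=23$ this is impossible, as $b=0$ and $a$ is odd.

For $\kappa^2/4=243$, the pair $(b_2,b_3)$ is $(5,0)$, $(6,4)$ or $(7,8)$ by \cite{Gua01}. Only $(7,8)$ allows a solution, namely $a=5$ and $b=-2$. The involution then acts trivially on $H^2$, so it commutes with the Looijenga--Lunts--Verbitsky algebra $\mathfrak{so}_9$ \cite{LL97}. The odd cohomology is its irreducible spin representation. So $b=\pm4$, a contradiction.

If $F_\iota$ is a K3 surface, the stabilizer of any point of $\Omega_\iota$ contains a Klein group. Otherwise it would be generated by reflections of order $3$, and by (3) it would be the product of $\langle\iota\rangle$ and a group of odd order, which is absurd.

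\subsubsection{The case $\kappa^2/4=243$}
We show that $|\Gamma|$ is odd. All stabilizers are then products of cyclic groups, by Lemma~\ref{lem:dim4}(i).

Consider a Klein group with mirrors of degrees $\delta_1,\delta_2,\delta_3$. Counting its fixed points on the first mirror gives $\delta_1(\delta_2+\delta_3)=8$ or $16$, according as this mirror is a K3 surface or a torus. By the table, the $\delta_i^2$ are $\frac43,12,12$. So each Klein group has exactly one K3 mirror. There is then no subgroup $C_2^3$, since each involution lies in three of its seven Klein subgroups.

Let $F_\iota$ be a K3 surface. Then $\iota$ lies in a Klein group, so $|\Omega_\iota|=36$. Each Klein group containing $\iota$ fixes $12$ of these points. So there are two such groups, $\langle\iota,s\rangle$ and $\langle\iota,s'\rangle$. The order of $ss'$ modulo $\iota$ is odd, since otherwise (3) would produce a subgroup $C_2^3$. By (1), applied to $ss'$ and $s\iota s'$, this order is $3$. By (2) and (4), an element of order $3$ fixes exactly one of the $36$ points, which is impossible. So $\Gamma$ contains no Klein group, and $F_\iota$ is a torus for every involution $\iota$.

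Suppose that such an $\iota$ exists. The stabilizers of the $12$ points of $\Omega_\iota$ are generated by reflections of order $3$, and so contain elements of order $4$. By (3), every element of order $4$ in $C(\iota)$ acts on $F_\iota$ as a translation. By the Lefschetz formula it fixes all of $\Omega_\iota$. So the elements of order dividing $4$ form a normal subgroup $Q$ of $C(\iota)$, and the point group of $C(\iota)$ on $F_\iota$ is $C_3$.

A reflection $r\in C(\iota)$ of order $3$ has fixed points on $F_\iota$, so it centralises no translation of order $2$. Hence $Q=Q_8$. The group $Q$ splits $\R^5$ as $\R^2\oplus\R^3$. As in the proof of Lemma~\ref{lem:cryst4}, it follows that each stabilizer on $\Omega_\iota$ is $G_4$ or $G_5$.

The mirror of $r$ meets $F_\iota$ in six points. It therefore contains two points of $\Omega_\iota$, and $r$ fixes three further points of $F_\iota$. These contribute $\frac6{12}+\frac24+\frac33=2$ to the Lefschetz number of $\iota r$. So exactly one point $x_r\in\Omega_\iota$ is an isolated fixed point of $r$. Its stabilizer must be $G_5$; let $z$ be a central element of order $3$ in it.

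As $z$ commutes with $Q$, it acts on $F_\iota$ as a translation. As it commutes with $r$, it commutes with every reflection $r'\in C(\iota)$ of order $3$, and so fixes every $x_{r'}$. By the Lefschetz formula for $\iota z$, there are at most three points $x_{r'}$. In $G_5$, only four subgroups of order $3$ are neither central nor generated by a reflection. So there are at most $12$ groups $\langle r'\rangle$, and each of their mirrors contains two points of $\Omega_\iota$. But each of the $12$ points lies on at least four mirrors, a contradiction.

\subsubsection{The case $\kappa^2/4=225$}
By (3) there are no elements of order $4$. So for a stabilizer $H$, the index $[H:Z(H)]$ is not divisible by $4$, and $H$ is complex reducible. By (1) and \cite{ST54}, $H$ is a product of groups $C_2$ and $C_3$, or $G(m,m,2)$ with $m\in\{3,5,6,7\}$, or $G(3,1,2)$, or $G(6,2,2)$.

An element of order $5$ or $7$ thus has eigenvalues $\zeta^{\pm1}$, each twice, at all its fixed points. Averaging the Lefschetz formula over the Galois group gives $10$ or $\frac92$ fixed points respectively. In the first case, the formula for $\Omega^1$ gives trace $-1$ on $H^{1,1}$, which is not congruent to $21$ modulo $5$. So neither order occurs.

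The list of stabilizers shows that reflections of order $3$ commute. They generate a normal elementary abelian subgroup $B$. It remains to show that no involution $\iota$ commutes with an element $t$ of order $3$.

Suppose first that $t$ is a reflection. Of the $16$ fixed points of $\iota$ on its mirror, six lie on $F_\iota$. The other ten have stabilizer $G(6,2,2)$. The centre of each of these stabilizers contains a subgroup of order $3$ of $C_B(\iota)$, and by (4) the ten subgroups are distinct. But $C_B(\iota)$ acts faithfully on $F_\iota$, so it has order at most $9$ by (K1). Hence no involution commutes with a reflection of order $3$, and $G(6,2,2)$ does not occur.

For any commuting pair $(\iota,t)$, the point of $\Omega_\iota$ fixed by $t$ therefore has stabilizer $G(6,6,2)$. The fixed points of $t$ on $F_\iota$ have stabilizer $G(3,1,2)$, so $B$ contains a reflection $r$. Let $K$ be a Klein group containing $\iota$. Then $C_B(K)=1$: by (4), a non-trivial element would lie with $K$ in a group $G(6,6,2)$, where they do not commute.

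By (2), each involution $s\in K$ centralises the non-trivial element $r\cdot srs$ of $B$. Suppose that $|C_B(s)|=3$. By (4), $C(s)$ then fixes a point of $\Omega_s$, so $C(s)=G(6,6,2)$. Its three Klein subgroups fix at most $12$ of the $28$ points of $\Omega_s$, which is impossible. So $|C_B(s)|=9$ for all three $s$, and $|B|=3^6$.

On the other hand, the abelian group $B/\langle r\rangle$ acts faithfully on the mirror of $r$. It permutes the nine fixed points there of another reflection of $B$, with stabilizers of order $3$. So $|B|\leq3^4$. This contradiction completes the proof of Proposition~\ref{prop:ihs}.\qed

\end{document}
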